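\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\AC}{\mathsf{AC}^0}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\OR}{OR}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{A degree hierarchy for constant-depth circuits over polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
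\maketitle

\begin{abstract}
We consider constant-depth circuits that receive the values of all polynomials of degree at most $k$ over $\F_2$ for free, and we ask whether they can compute polynomials of degree $k+1$. For $k=1$ this is the inner product problem for $\AC$ over parities, which was recently solved by a two-party rigidity argument. That argument does not apply when $k\ge2$. For every $k\le n^{1/5-\delta}$, we give an explicit polynomial of degree $k+1$ in $n$ variables that such circuits of depth $d$ and size $2^{n^{\delta/(8d)}}$ compute on at most a fraction $1/2+o(1)$ of the inputs. The generalized inner product has the same property for $k\le(1-\delta)\log n$. As a consequence, polynomial-size $\AC[\oplus]$ circuits with two layers of parity gates are strictly stronger than those with one layer, and the cost of removing a layer is not bounded by any fixed quasipolynomial. The proofs use the Smith normal form of multiplication operators over the ring $\Z_2[2^{1/k}]$.\\[1mm]

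\noindent\textbf{Keywords:} Boolean function, algebraic degree, constant-depth circuit, generalized inner product, Smith normal form.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $f\colon\F_2^n\to\F_2$ be a Boolean function. It has a unique representation as a multilinear polynomial over $\F_2$, and the \textit{degree} of $f$ is the degree of this polynomial. Every polynomial of degree $k+1$ can be written as
$$f=x_1P_1+\cdots+x_nP_n+P_0,\qquad \deg P_i\le k.$$
So $f$ is obtained from polynomials of degree $k$ by one layer of AND gates and one parity gate.

The subject of this article is whether the last parity gate can be avoided. We allow a constant-depth circuit of AND, OR and NOT gates to read any number of polynomials of degree at most $k$, and we ask whether it can compute every polynomial of degree $k+1$ in polynomial size. The case $k=1$ was raised in connection with matrix rigidity~\cite{SV12} and with weak pseudorandom functions~\cite{ABGKR14}. The general case is an algebraic form of the polynomial hierarchy in multiparty communication, because polynomials of degree $k$ are easy for $k+1$ players in the number-on-forehead model~\cite{HG91}. It also governs the power of circuits in which parity gates may occur in the middle, but only in one layer.

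\subsection{Preliminaries}
All logarithms are to base $2$, and $[n]=\{1,\dots,n\}$. For $I\subseteq[n]$ we write $x^I=\prod_{i\in I}x_i$. We identify $\F_2^n$ with $\{0,1\}^n$. When a Boolean function occurs in a computation in characteristic zero, its values are the integers $0$ and $1$. Probabilities over inputs refer to the uniform distribution.

\begin{definition}
Let $k,d,S\ge1$ be integers. A \textit{circuit over degree $k$} consists of AND and OR gates of unbounded fan-in and of negations, and its inputs are arbitrary polynomials of degree at most $k$ in $x_1,\dots,x_n$. It has \textit{size} $S$ if it has at most $S$ AND and OR gates, and \textit{depth} $d$ if every path contains at most $d$ of them.
\end{definition}

Neither the negations nor the input polynomials count towards the size.

We use two families of polynomials of degree $k+1$. Let $e_k(y)=\sum_{|I|=k}y^I$ be the elementary symmetric polynomial of degree $k$ in $4k^2$ variables. Define
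\begin{align}
G_{n,k}&=\sum_{i=1}^{t}x_i\,y_{i,1}\cdots y_{i,k}, & t&=\Big\lfloor\frac{n}{k+1}\Big\rfloor,\label{eq:G}\\
Q_{n,k}&=\sum_{i=1}^{t}x_i\,e_k(y_{i,1},\dots,y_{i,4k^2}), & t&=\Big\lfloor\frac{n}{4k^2+1}\Big\rfloor.\label{eq:Q}
\end{align}
Both are regarded as functions of $n$ variables, some of which may be unused. The function $G_{n,k}$ is the \textit{generalized inner product}, and $G_{n,1}$ is the \textit{inner product}.

\subsection{Circuits over polynomials: the known cases}
Most of the earlier work concerns $k=1$. Servedio and Viola~\cite{SV12} and Akavia, Bogdanov, Guo, Kamath and Rosen~\cite{ABGKR14} asked whether the inner product has polynomial-size constant-depth circuits over degree $1$; see also~\cite{FIKK20}. Exponential lower bounds were known for depth $2$~\cite{CS16}. For arbitrary constant depth, the bounds of Cheraghchi, Grigorescu, Juba, Wimmer and Xie~\cite{CGJWX18} and of Bun, Kothari and Thaler~\cite{BKT18} were only slightly superlinear. Cao, Qi and Wang recently proved the following theorem, using results of OpenAI on the asymptotic spectrum of tensors.

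\begin{theorem}\cite[Theorem 1.1]{CQW26}\label{thm:cqw}
Let $m\ge100$. Over a field of characteristic different from $2$, every matrix of rank at most $2^{\sqrt m}$ differs from the Walsh--Hadamard matrix of order $2^m$ in more than a fraction $1/512$ of its entries.
\end{theorem}

It follows that the inner product is outside the two-party communication polynomial hierarchy~\cite[Corollary 1.4]{CQW26}. A linear form is the sum of a function of one player's input and a function of the other's, so this settles the case $k=1$. The argument stops there: for $k\ge2$ the inner product is itself an admissible input, so the inputs no longer have small rank.

For $k\ge2$, the available tool is the approximation method of Razborov and Smolensky~\cite{Raz87,Smo87}. A circuit over degree $k$ of size $S$ and depth $d$ agrees, on a fraction $1-\varepsilon$ of the inputs, with a polynomial of degree at most $k\lceil\log(S/\varepsilon)\rceil^d$. This gives lower bounds for functions such as majority. It says nothing about a polynomial of degree $k+1$, which already has lower degree than the approximation. For $k$ below roughly $\frac12\log n$, the generalized inner product has exponentially small correlation with polynomials of degree $k$~\cite{BNS92,VW08}, and this handles circuits of depth $2$. To our knowledge, for no $k\ge2$ was a polynomial of degree $k+1$ known to require superpolynomial size in every constant depth.

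A related question concerns $\AC[\oplus]$, the class of constant-depth circuits with AND, OR and parity gates. At a quasipolynomial cost in size, such a circuit can be rewritten with a single layer of parity gates~\cite{AH94}. As far as we know, it was open whether a polynomial cost suffices when the new circuit may have any constant depth.

We answer both questions. The main result is that a circuit $C$ over degree $k$ of size $S$ and depth $d$ satisfies
$$\Pr_x\big[C(x)=Q_{n,k}(x)\big]\le\frac12+\frac{18\,k^{5/2}\,(8\log(nS))^{2d}}{\sqrt n}.$$
As in Smolensky's method~\cite{Smo87}, we approximate the circuit by a polynomial and then count dimensions. The difference is that we work in characteristic zero, with a $2$-adic valuation adapted to $k$. The depth of the circuit then affects only the denominators of the approximation, while the threshold between degree $k$ and degree $k+1$ stays in place. Theorem~\ref{thm:cqw} is not used. Apart from standard algebra, we rely on Wilson's rank formula for inclusion matrices and, for the second question, on the switching lemma.

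Section~\ref{sec:approx} introduces a ring of functions that contains $(-1)^P$ for every polynomial $P$ of degree at most $k$, and shows that circuits over degree $k$ are close to this ring (Proposition~\ref{prop:approx}). In Section~\ref{sec:exponents}, we bound the distance of a Boolean function from the ring in terms of a Smith normal form (Theorem~\ref{thm:distance}), and we compute that form for a class of polynomials of degree $k+1$. Section~\ref{sec:hierarchy} contains the degree hierarchy (Theorem~\ref{thm:main}). In Section~\ref{sec:layers}, we deduce lower bounds for circuits with one layer of parity gates that are optimal up to a constant factor in the exponent (Theorem~\ref{thm:layers}). Section~\ref{sec:conclusion} lists some open problems.

\section{Approximating circuits by integral functions}\label{sec:approx}

Fix $k\ge1$. Let $\varpi$ be a root of $T^k-2$ over the field $\Q_2$ of $2$-adic numbers, and put $K=\Q_2(\varpi)$ and $\cO=\Z_2[\varpi]$. Since $T^k-2$ is an Eisenstein polynomial, $\cO$ is a discrete valuation ring with maximal ideal $\varpi\cO$ and residue field $\F_2$. We normalize the valuation so that $\varpi$ has valuation $1$. Then $2$ has valuation $k$.

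Let $V_n$ be the $K$-algebra of all functions $\{0,1\}^n\to K$ with pointwise operations. The functions
$$X_I=\varpi^{|I|}x^I,\qquad I\subseteq[n],$$
form a basis of $V_n$.

\begin{definition}
We denote by $\Lambda_n$ the $\cO$-span of the functions $X_I$. Its elements are called \textit{integral}.
\end{definition}

Since $x_i^2=x_i$, we have $X_IX_J=\varpi^{|I\cap J|}X_{I\cup J}$. Hence $\Lambda_n$ is a ring, and
$$A_n:=\Lambda_n/\varpi\Lambda_n\cong\F_2[Y_1,\dots,Y_n]/(Y_1^2,\dots,Y_n^2),$$
where $X_I$ maps to $Y^I=\prod_{i\in I}Y_i$. The algebra $A_n$ is graded by degree.

\begin{lemma}\label{lem:sign}
Let $P=\sum_{I\in\mathcal I}x^I$ be a polynomial over $\F_2$ of degree at most $k$. Then $(-1)^P$ and $2P$ are integral. The image of $(-1)^P$ in $A_n$ is
$$\prod_{I\in\mathcal I,\ |I|=k}(1+Y^I).$$
\end{lemma}
\begin{proof}
We have
$$(-1)^P=\prod_{I\in\mathcal I}(1-2x^I)=\prod_{I\in\mathcal I}\big(1-\varpi^{k-|I|}X_I\big).$$
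Every factor is integral, and the factors with $|I|<k$ reduce to $1$ modulo $\varpi$. Finally, $2P=1-(-1)^P$.
\end{proof}

\begin{remark}
Giving each variable the $2$-adic weight $1/k$ is the bookkeeping behind the divisibility theorem of Ax~\cite{Ax64}. For $k=1$, the ring $\Lambda_n$ consists of the functions whose Fourier coefficients are $2$-adic integers. For $k=2$, it is the $2$-adic form of the balanced Barnes--Wall lattice of~\cite{NRS01}.
\end{remark}

The next lemma is due to Tarui~\cite{Tar93} and to Beigel, Reingold and Spielman~\cite{BRS91}. We include the proof because we need the coefficients to be integers.

\begin{lemma}\label{lem:or}
Let $m,\ell\ge1$. There is a random polynomial $p\in\Z[z_1,\dots,z_m]$ of degree at most $\ell(\lceil\log m\rceil+1)$ such that, for every $z\in\{0,1\}^m$,
$$\Pr\big[p(z)\ne\OR(z)\big]\le(5/6)^\ell.$$
\end{lemma}
\begin{proof}
For $1\le a\le\ell$ and $0\le j\le\lceil\log m\rceil$, choose independent sets $T_{a,j}\subseteq[m]$, where each element belongs to $T_{a,j}$ independently with probability $2^{-j}$. Put
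$$p(z)=1-\prod_{a,j}\Big(1-\sum_{i\in T_{a,j}}z_i\Big).$$
Then $p(0)=0$. Let $z$ have weight $w\ge1$, and choose $j$ with $2^{j-1}<w\le2^j$. If $w=1$, then $j=0$ and the sum over $T_{a,0}$ equals $1$. Otherwise, the sum over $T_{a,j}$ equals $1$ with probability
$$w2^{-j}(1-2^{-j})^{w-1}>\frac1{2e}>\frac16.$$
If this happens for some $a$, then $p(z)=1$.
\end{proof}

We can now show that a small circuit agrees almost everywhere with an integral function divided by a small power of $2$.

\begin{proposition}\label{prop:approx}
Let $C$ be a circuit over degree $k$ of size $S$ and depth $d$, and let $0<\varepsilon\le1/2$. There are an integer $D$ with $1\le D\le(8\log(S/\varepsilon))^{2d}$ and a function $h\in V_n$ such that
$$2^Dh\in\Lambda_n\qquad\text{and}\qquad\Pr_x\big[h(x)\ne(-1)^{C(x)}\big]\le\varepsilon.$$
\end{proposition}
\begin{proof}
Put $L=\log(S/\varepsilon)\ge1$ and $\ell=\lceil4L\rceil+4$. Since $(5/6)^4<1/2$, both $(5/6)^\ell$ and $2^{-\ell}$ are at most $\varepsilon/(2S)$.

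By De Morgan's laws, we may assume that all gates are OR gates, with negations on the wires. The negation of an input polynomial again has degree at most $k$. So each gate reads some polynomials of degree at most $k$, and at most $2S$ distinct wires that come from other gates.

At each gate, replace the polynomials that it reads by $\ell$ independent uniformly random $\F_2$-linear combinations of them. These combinations have degree at most $k$, and on any fixed input the value of the gate changes with probability at most $2^{-\ell}$. The gate now has at most $2S+\ell$ inputs. Replace it by an independent random polynomial from Lemma~\ref{lem:or}, and write each negation as $1-z$. As $\ell\le9L$ and $2S+\ell\le2^{L+3}$, this polynomial has degree at most
$$D_0:=\ell\big(\lceil\log(2S+\ell)\rceil+1\big)\le9L\cdot6L\le(8L)^2.$$

Composing these polynomials gives a random function $g\colon\{0,1\}^n\to\Z$. It is an integer polynomial of degree at most $D=D_0^d$ in Boolean functions of degree at most $k$. By Lemma~\ref{lem:sign}, we have $2^Dg\in\Lambda_n$.

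Fix $x$. Call a gate faulty if its replacement gives the wrong value when the wires from other gates carry their correct values. Each gate is faulty with probability at most $\varepsilon/S$, and $g(x)=C(x)$ if no gate is faulty. Hence some outcome of the random choices satisfies $\Pr_x[g(x)\ne C(x)]\le\varepsilon$. Take $h=1-2g$.
\end{proof}

\section{Exponents of multiplication operators}\label{sec:exponents}

In this section, we show how to prove that a Boolean function is far from all integral functions with small denominators.

For $h\in V_n$, let $M_h$ be the matrix of multiplication by $h$ in the basis $(X_I)$. We use two of its properties. First, multiplication by $h$ is diagonal in the basis of indicator functions of points, so
\begin{equation}\label{eq:rank}
\rank M_h=|\{x\colon h(x)\ne0\}|.
\end{equation}
Second, $\Lambda_n$ is a ring, so all entries of $M_h$ have valuation at least $-s$ whenever $\varpi^sh\in\Lambda_n$.

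Two matrices $M,M'\in K^{N\times N}$ are \textit{equivalent} if $M'=UMV$ for some $U,V\in\GL_N(\cO)$. By the Smith normal form, an invertible matrix is equivalent to $\diag(\varpi^{a_1},\dots,\varpi^{a_N})$ for a unique multiset of integers $a_1,\dots,a_N$. We call these integers its \textit{exponents}.

\begin{definition}
For a Boolean function $f$, let $Z_f$ be a uniformly random member of the multiset of exponents of $M_{(-1)^f}$.
\end{definition}

The following theorem converts the distribution of $Z_f$ into a bound on Hamming distance. It places no restriction on the size of $h$, or on the number of terms needed to write it down.

\begin{theorem}\label{thm:distance}
Let $f$ be a Boolean function of $n$ variables, let $s\ge0$ be an integer, and let $h\in V_n$ satisfy $\varpi^sh\in\Lambda_n$. Then
$$\Pr_x\big[h(x)\ne(-1)^{f(x)}\big]\ge\Pr[Z_f<-s].$$
\end{theorem}
\begin{proof}
Choose $U,V\in\GL_{2^n}(\cO)$ such that $\Delta=UM_{(-1)^f}V$ is diagonal with entries $\varpi^{a_i}$. All entries of $B=UM_hV$ have valuation at least $-s$. Let $J=\{i\colon a_i<-s\}$, and let $\Delta_J$ and $B_J$ be the principal submatrices indexed by $J$. The entries of $\Delta_J^{-1}B_J$ lie in $\varpi\cO$. Therefore the determinant of $I-\Delta_J^{-1}B_J$ is a unit, and
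$$\Delta_J-B_J=\Delta_J\big(I-\Delta_J^{-1}B_J\big)$$
is invertible. It follows that $M_{(-1)^f-h}$ has rank at least $|J|$. By~\eqref{eq:rank}, the functions $(-1)^f$ and $h$ differ in at least $|J|$ points.
\end{proof}

Exponents behave well under sums of functions in disjoint variables.

\begin{lemma}\label{lem:sum}
Let $f(x,y)=f_1(x)+f_2(y)$, where $f_1$ and $f_2$ are Boolean functions of disjoint sets of variables. Then $Z_f$ is distributed as the sum of independent copies of $Z_{f_1}$ and $Z_{f_2}$. In particular, unused variables do not affect $Z_f$.
\end{lemma}
\begin{proof}
The basis $(X_I)$ for $f$ is the tensor product of the bases for $f_1$ and $f_2$. Hence $M_{(-1)^f}=M_{(-1)^{f_1}}\otimes M_{(-1)^{f_2}}$. The Kronecker product of two matrices that are invertible over $\cO$ is invertible over $\cO$, so we may bring both factors to diagonal form. For the last statement, take $f_2=0$.
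\end{proof}

It remains to understand a single summand of~\eqref{eq:G} or~\eqref{eq:Q}. This depends on the following quantity.

\begin{definition}
Let $P=\sum_{I\in\mathcal I}y^I$ be a polynomial of degree $k$ in $b$ variables, and put $\omega_P=\sum_{I\in\mathcal I,\,|I|=k}Y^I\in A_b$. We define
$$\rho(P)=2^{-b}\dim_{\F_2}(\omega_PA_b).$$
\end{definition}

Note that $0<\rho(P)\le1$.

\begin{proposition}\label{prop:block}
Let $P$ be a polynomial of degree $k$ in $y_1,\dots,y_b$, and let $f=x_0P(y)$. There is a number $\theta$ with $\rho(P)/2\le\theta\le1/4$ such that
$$\Pr[Z_f=1]=\Pr[Z_f=-1]=\theta,\qquad\Pr[Z_f=0]=1-2\theta.$$
\end{proposition}
\begin{proof}
Let $g=(-1)^P$, and let $G$ be the matrix of multiplication by $g$ on $V_b$. By Lemma~\ref{lem:sign}, the entries of $G$ lie in $\cO$, and clearly $G^2=I$.

We have $(-1)^f=1+x_0(g-1)$ and $x_0(-1)^f=x_0g$. List the basis of $V_{b+1}$ with the functions $X_I$ first and the functions $\varpi x_0X_I$ second, where $I\subseteq[b]$. Then
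$$M_{(-1)^f}=\begin{pmatrix}I&0\\ \varpi^{-1}(G-I)&G\end{pmatrix}.$$
Multiplying on the left by $\diag(I,G)$ gives the equivalent matrix
$$\begin{pmatrix}I&0\\ \varpi^{-1}B&I\end{pmatrix},\qquad B=I-G.$$
Choose $U,V\in\GL_{2^b}(\cO)$ with $UBV=\diag(\beta_1,\dots,\beta_{2^b})$. Multiply on the left by $\diag(V^{-1},U)$ and on the right by $\diag(V,U^{-1})$. After reordering rows and columns, the result is the direct sum of the matrices
$$\begin{pmatrix}1&0\\ \varpi^{-1}\beta_i&1\end{pmatrix}.$$
If $\beta_i\in\varpi\cO$, this matrix has exponents $0,0$. If $\beta_i$ is a unit, then the least valuation of an entry is $-1$ and the determinant is $1$, so the exponents are $-1,1$. The number of units among the $\beta_i$ is the rank $r$ of the reduction $\overline B$ of $B$ modulo $\varpi$. Thus $Z_f$ has the stated distribution with $\theta=r/2^{b+1}$.

Since $B^2=2B$, we have $\overline B^2=0$. Hence $r\le2^{b-1}$ and $\theta\le1/4$.

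By Lemma~\ref{lem:sign}, the map $\overline B$ is multiplication in $A_b$ by $\omega_P+\eta$, where all terms of $\eta$ have degree greater than $k$. Choose monomials $u_1,\dots,u_m$ such that the products $\omega_Pu_i$ form a basis of $\omega_PA_b$. Let $u$ be a nonzero linear combination of the $u_i$, and let $u'$ be its homogeneous part of lowest degree, say of degree $j$. The part of $(\omega_P+\eta)u$ of degree $j+k$ is $\omega_Pu'$, which is nonzero. So $\overline B$ is injective on the span of the $u_i$. This gives $r\ge m=2^b\rho(P)$.
\end{proof}

\begin{example}
For $k=1$ and $P=y_1$, we have $\rho(P)=1/2$. Multiplication by $(-1)^{x_0y_1}$ has exponents $-1,0,0,1$. For the inner product of $t$ pairs of variables, $Z_f+t$ therefore has the binomial distribution with parameters $2t$ and $1/2$.
\end{example}

In general, the exponents of a sum of $t$ copies spread over an interval of length of order at least $\sqrt{\rho(P)t}$. This gives our general lower bound.

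\begin{theorem}\label{thm:general}
Let $P$ be a polynomial of degree $k$ in $b$ variables, let $t\ge1$ and $n\ge t(b+1)$, and consider the function
$$F=\sum_{i=1}^tx_i\,P(y_{i,1},\dots,y_{i,b})$$
of $n$ variables. Put $\rho=\rho(P)$. Then the following hold.
\begin{enumerate}
\item If $s\ge0$ is an integer and $\varpi^sh\in\Lambda_n$, then
$$\Pr_x\big[h(x)=(-1)^{F(x)}\big]\le\frac12+\frac{2s+1}{3\sqrt{\rho t}}.$$
\item If $C$ is a circuit over degree $k$ of size $S$ and depth $d$, then
$$\Pr_x\big[C(x)=F(x)\big]\le\frac12+\frac{2k\,(8\log(nS))^{2d}}{\sqrt{\rho t}}.$$
\end{enumerate}
\end{theorem}
\begin{proof}
\emph{1.} By Lemma~\ref{lem:sum}, $Z_F$ is a sum of $t$ independent copies of the variable in Proposition~\ref{prop:block}. The characteristic function of that variable is $1-4\theta\sin^2(\xi/2)$. It is nonnegative because $\theta\le1/4$, and for $|\xi|\le\pi$ it is at most $\exp(-4\theta\xi^2/\pi^2)$. By Fourier inversion, every integer $j$ satisfies
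$$\Pr[Z_F=j]\le\frac1{2\pi}\int_{-\infty}^{\infty}e^{-4\theta t\xi^2/\pi^2}\,d\xi=\frac{\sqrt\pi}{4\sqrt{\theta t}}\le\frac2{3\sqrt{\rho t}},$$
where we used $\theta\ge\rho/2$. Since $Z_F$ is symmetric,
$$\Pr[Z_F<-s]=\frac{1-\Pr[|Z_F|\le s]}2\ge\frac12-\frac{2s+1}{3\sqrt{\rho t}}.$$
Now apply Theorem~\ref{thm:distance}.

\emph{2.} Take $h$ and $D$ from Proposition~\ref{prop:approx} with $\varepsilon=1/n$. As $2^D=\varpi^{kD}$, the first part applies with $s=kD$. Using $2kD+1\le3kD$, we obtain
$$\Pr[C=F]\le\Pr\big[h=(-1)^F\big]+\Pr\big[h\ne(-1)^C\big]\le\frac12+\frac{kD}{\sqrt{\rho t}}+\frac1n.$$
The last term is at most $kD/\sqrt{\rho t}$, because $\rho t\le n$. Finally, $D\le(8\log(nS))^{2d}$.
\end{proof}

\section{The degree hierarchy}\label{sec:hierarchy}

To apply Theorem~\ref{thm:general}, we need polynomials $P$ for which $\rho(P)$ is large. The monomial $P=y_1\cdots y_k$ in $k$ variables has $\rho(P)=2^{-k}$, which is enough when $k$ is below $\log n$. For larger $k$ we use $e_k$. Multiplication by $\omega_{e_k}$ is described by inclusion matrices, whose ranks were determined by Wilson.

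\begin{theorem}\cite{Wil90}\label{thm:wilson}
Let $0\le s\le u$ and $s+u\le b$. Let $W_{s,u}$ be the inclusion matrix of the $s$-subsets of $[b]$ against the $u$-subsets of $[b]$. The rank of $W_{s,u}$ over $\F_2$ is
$$\sum_i\left(\binom bi-\binom b{i-1}\right),$$
where the sum runs over those $i$ with $0\le i\le s$ for which $\binom{u-i}{s-i}$ is odd, and $\binom b{-1}=0$.
\end{theorem}

\begin{proposition}\label{prop:ek}
The polynomial $e_k$ in $b=4k^2$ variables satisfies $\rho(e_k)\ge1/(8k)$.
\end{proposition}
\begin{proof}
Multiplication by $\omega_{e_k}$ sends $Y^J$ to the sum of all $Y^{J'}$ with $J'\supseteq J$ and $|J'|=|J|+k$. So its restriction to the part of $A_b$ of degree $s$ is given by $W_{s,s+k}$. With $s_0=\lfloor(b-k)/2\rfloor$, it follows that
$$2^b\rho(e_k)\ge\sum_{s=0}^{s_0}\rank W_{s,s+k},$$
and Theorem~\ref{thm:wilson} applies to every term.

Let $q$ be the least power of $2$ greater than $k$, so that $q\le2k$. By Lucas's theorem, $\binom{k+j}j$ is odd whenever $q$ divides $j$. All terms in Wilson's formula are nonnegative, and we keep only those with $i=s-lq$ for an integer $l\ge0$. For each $l$, the sum over $s$ telescopes, and we get
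$$2^b\rho(e_k)\ge\sum_{0\le l\le s_0/q}\binom b{s_0-lq}\ge\frac1q\sum_{i=0}^{s_0}\binom bi.$$
The last step holds because $\binom bi$ increases for $i\le s_0$.

There are at most $k$ integers $i$ with $s_0<i<b-s_0$, and each satisfies $\binom bi\le2^b/\sqrt b=2^b/(2k)$. By symmetry, $\sum_{i\le s_0}\binom bi\ge2^b/4$. Hence $\rho(e_k)\ge1/(4q)\ge1/(8k)$.
\end{proof}

We arrive at the main result.

\begin{theorem}\label{thm:main}
Let $C$ be a circuit over degree $k$ in $n$ variables, of size $S$ and depth $d$.
\begin{enumerate}
\item If $n\ge4k^2+1$, then
$$\Pr_x\big[C(x)=Q_{n,k}(x)\big]\le\frac12+\frac{18\,k^{5/2}\,(8\log(nS))^{2d}}{\sqrt n}.$$
\item If $n\ge k+1$, then
$$\Pr_x\big[C(x)=G_{n,k}(x)\big]\le\frac12+\frac{4\,k^{3/2}\,2^{k/2}\,(8\log(nS))^{2d}}{\sqrt n}.$$
\end{enumerate}
\end{theorem}
\begin{proof}
We apply the second part of Theorem~\ref{thm:general}, and use that $\lfloor a\rfloor\ge a/2$ for $a\ge1$.

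\emph{1.} Here $t\ge n/(10k^2)$, and $\rho\ge1/(8k)$ by Proposition~\ref{prop:ek}. Thus $\sqrt{\rho t}\ge\sqrt n/(9k^{3/2})$.

\emph{2.} Here $t\ge n/(4k)$ and $\rho=2^{-k}$. Thus $\sqrt{\rho t}\ge\sqrt n/(2k^{1/2}2^{k/2})$.
\end{proof}

Both polynomials are themselves inputs for circuits over degree $k+1$. So the next corollary shows that each additional degree gives an exponential gain.

\begin{corollary}\label{cor:hierarchy}
Fix $\delta>0$ and $d\ge1$, and let $n$ be sufficiently large. Let $F=Q_{n,k}$ with $1\le k\le n^{1/5-\delta}$, or let $F=G_{n,k}$ with $1\le k\le(1-\delta)\log n$. Then every circuit over degree $k$ of depth $d$ and size at most $2^{n^{\delta/(8d)}}$ agrees with $F$ on at most a fraction $1/2+n^{-\delta/5}$ of the inputs.
\end{corollary}
\begin{proof}
For such circuits, $(8\log(nS))^{2d}\le16^{2d}n^{\delta/4}$. In the first case, $k^{5/2}/\sqrt n\le n^{-5\delta/2}$. In the second case, $k^{3/2}2^{k/2}/\sqrt n\le(\log n)^{3/2}n^{-\delta/2}$. The claim follows from Theorem~\ref{thm:main}.
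\end{proof}

\begin{remark}
\emph{1.} The lower bound has the right form. Both polynomials are parities of at most $n$ ANDs of input polynomials. So for $d\ge3$ they have circuits over degree $k$ of depth $d$ and size $2^{n^{O(1/d)}}$.

\noindent\emph{2.} The range of $k$ for $G_{n,k}$ is essentially the largest possible, since $G_{n,k}$ vanishes on all but a fraction $n2^{-k}$ of the inputs.

\noindent\emph{3.} If $R$ is a single polynomial of degree at most $k$, we may take $h=(-1)^R$ and $s=0$ in Theorem~\ref{thm:general}. This gives $\Pr[R=Q_{n,k}]\le1/2+3k^{3/2}/\sqrt n$, which is nontrivial for all $k=o(n^{1/3})$.
\end{remark}

\section{Circuits with one layer of parity gates}\label{sec:layers}

We now consider ordinary circuits on Boolean variables, with AND, OR and parity gates of unbounded fan-in. Negations are free, and the size and the depth count the gates of all three types.

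\begin{definition}
A circuit has \textit{$j$ layers of parity gates} if every path contains at most $j$ parity gates.
\end{definition}

A circuit with one layer of parity gates may have arbitrary constant-depth AND/OR circuits both above and below that layer. We will reduce the part below the layer to polynomials of low degree by a random restriction. To make the hard function survive the restriction, we replace each of its variables by a parity, as Razborov and Wigderson did in~\cite{RW93}. For a function $f$ of $m$ variables, define the function $f^\oplus$ of $N=m^2$ variables by
$$f^\oplus(z)=f(u_1,\dots,u_m),\qquad u_i=z_{i,1}+\cdots+z_{i,m}\in\F_2.$$

A \textit{$p$-random restriction} leaves each variable free with probability $p$ and otherwise sets it to a uniformly random bit, independently for all variables. We use H{\aa}stad's switching lemma in the following form.

\begin{theorem}[{\cite{Has86}, see \cite[Section 4.4]{OD14}}]\label{thm:switching}
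Let $f$ be a DNF or a CNF of width at most $w$. After a $p$-random restriction, $f$ has decision tree depth at least $s$ with probability at most $(5pw)^s$.
\end{theorem}

\begin{lemma}\label{lem:restrict}
Fix $d\ge1$. Let $N=m^2$ be sufficiently large, let $1\le k\le N^{1/(20d)}$, and let $f$ be a Boolean function of $m$ variables. Suppose that $f^\oplus$ has a circuit with one layer of parity gates, of depth $d$ and size $S$, where $1\le S\le N^{k/(20d)}$. Then $f$ has a circuit over degree $k$ of depth $d$ and size $S$.
\end{lemma}
\begin{proof}
Call an AND or OR gate \textit{low} if no path leads to it from a parity gate. Apply $d$ independent $p$-random restrictions in succession, with $p=N^{-1/(4d)}$. We want every low gate at depth at most $i$ to have decision tree depth at most $k$ after the $i$-th restriction.

Suppose that this holds for $i-1$. The variables have decision tree depth at most $1\le k$. So a low gate at depth $i$ is an OR or an AND of decision trees of depth at most $k$, and hence a DNF or a CNF of width at most $k$. For large $N$,
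$$5pk\le5N^{-1/(5d)}\le N^{-1/(10d)}.$$
By Theorem~\ref{thm:switching}, this gate fails with probability at most $N^{-(k+1)/(10d)}$. The probability that some low gate fails is therefore at most
$$SN^{-(k+1)/(10d)}\le N^{-1/(10d)}.$$

Each variable stays free with probability $p^d=N^{-1/4}$. The probability that some row $z_{i,1},\dots,z_{i,m}$ has no free variable is at most $m\exp(-N^{1/4})$. So there is an outcome in which no low gate fails and every row has a free variable.

Fix such an outcome, keep one free variable in each row, and set the other free variables to $0$. Each $u_i$ is now the remaining variable of row $i$ or its negation. The circuit thus computes $f$ in the variables $u_1,\dots,u_m$.

A decision tree of depth at most $k$ computes a polynomial of degree at most $k$. Since there is only one layer of parity gates, every input of a parity gate is a variable, a constant or a low gate, possibly negated. Hence all low gates and all parity gates compute polynomials of degree at most $k$. Regarding them as inputs, we obtain the required circuit.
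\end{proof}

\begin{theorem}\label{thm:layers}
Fix $d\ge1$, and let $N=m^2$ be sufficiently large. Let $f=Q_{m,k}$ with $1\le k\le N^{1/(20d)}$, or let $f=G_{m,k}$ with $1\le k\le\frac14\log N$. Then every circuit of depth $d$ with one layer of parity gates that computes $f^\oplus$ has size greater than $N^{k/(20d)}$.
\end{theorem}
\begin{proof}
In both cases $k\le N^{1/(20d)}$ and $m\ge4k^2+1$, once $N$ is large. Suppose that there is such a circuit of size $S\le N^{k/(20d)}$. By Lemma~\ref{lem:restrict}, $f$ has a circuit over degree $k$ of depth $d$ and size $S$. Note that $\log(mS)\le k\log N$ and $\sqrt m=N^{1/4}$.

If $f=Q_{m,k}$, then Theorem~\ref{thm:main} gives
$$\frac12\le18\,k^{5/2}(8k\log N)^{2d}N^{-1/4}\le18\,(8\log N)^{2d}N^{-1/40},$$
where we used $(2d+5/2)/(20d)\le9/40$. If $f=G_{m,k}$, then $2^{k/2}\le N^{1/8}$, and Theorem~\ref{thm:main} gives
$$\frac12\le4\,k^{3/2}(8k\log N)^{2d}N^{-1/8}$$
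with $k\le\log N$. Both inequalities are false for large $N$.
\end{proof}

\begin{remark}
The function $f^\oplus$ has degree $k+1$. Its polynomial representation is therefore a circuit of depth $2$ with one parity gate and at most $N^{k+1}$ AND gates. So Theorem~\ref{thm:layers} is optimal up to the constant in the exponent.
\end{remark}

With a second layer of parity gates, these functions become easy.

\begin{corollary}\label{cor:layers}
Let $N=m^2$ tend to infinity.
\begin{enumerate}
\item For $k=\lfloor\frac14\log N\rfloor$, the function $G_{m,k}^\oplus$ has a circuit of depth $3$ with $O(N)$ wires and two layers of parity gates. In every fixed depth, circuits with one layer of parity gates need size $N^{\Omega(\log N)}$ to compute it.
\item Fix $a\ge1$ and let $k=\lfloor(\log N)^a\rfloor$. The function $Q_{m,k}^\oplus$ has a circuit of constant depth and polynomial size with two layers of parity gates. In every fixed depth, circuits with one layer of parity gates need size $2^{\Omega((\log N)^{a+1})}$ to compute it.
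\end{enumerate}
\end{corollary}
\begin{proof}
The lower bounds follow from Theorem~\ref{thm:layers}. The first upper bound is the definition of $G_{m,k}^\oplus$.

For the second, it suffices to compute $e_k$ by an AND/OR circuit of constant depth and size $N^{O(1)}$. The value of $e_k$ depends only on the weight of its $4k^2$ inputs, and we compute this weight by repeated addition. All partial sums have $O(\log\log N)$ bits. A group of $\lfloor\sqrt{\log N}\rfloor$ such numbers has $O(\log N)$ bits in total, so each bit of their sum is a DNF of size $N^{O(1)}$. After $O(a)$ rounds only one number is left, and one more DNF gives $e_k$.
\end{proof}

The second part shows that no fixed quasipolynomial bounds the cost of the reduction to one layer of parity gates, whatever constant depth is allowed. It uses Theorem~\ref{thm:main} for degrees $k$ above $\log n$.

\section{Conclusion and open problems}\label{sec:conclusion}

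We proved that constant-depth circuits over polynomials of degree $k$ need exponential size to compute, or even to approximate, an explicit polynomial of degree $k+1$, for all $k\le n^{1/5-\delta}$. We also separated one layer of parity gates from two in polynomial size. Both results rest on the fact that changing a function in a few points changes its multiplication operator by a matrix of small rank, and such a change cannot remove many negative exponents. The method leaves the following questions open.
\begin{enumerate}
\item Our bounds on the advantage over $1/2$ are never smaller than $n^{-1/2}$. For fixed $k\ge2$, is the advantage of polynomial-size circuits on $G_{n,k}$ exponentially small?
\item Does the hierarchy remain strict for $k$ larger than $n^{1/5}$?
\item For $k\ge2$, does the lower bound for $G_{n,k}$ hold when the inputs of the circuit are arbitrary cylinder intersections for $k+1$ players? Our proof uses the degree of the inputs in Lemma~\ref{lem:sign}.
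\item Is the hierarchy by the number of layers of parity gates strict at every level, for circuits of constant depth and polynomial size?
\item Akavia et al.~\cite{ABGKR14} conjecture that every function with polynomial-size constant-depth circuits over degree $1$ has a Fourier coefficient of size at least $2^{-(\log n)^{O(1)}}$. Take $k=1$. Must $|Z_f|$ be large with constant probability whenever all Fourier coefficients of $(-1)^f$ are very small? A suitable quantitative answer would prove the conjecture.
\end{enumerate}

\end{document}
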